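\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\lo{{\rm lo}}
\def\hi{{\rm hi}}

\title[Physical measures for one-dimensional center]{Physical measures and exponential mixing for partially hyperbolic diffeomorphisms with one-dimensional center}
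\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A partially hyperbolic diffeomorphism with one-dimensional center is \emph{rough} if the bundle $E^u\oplus E^s$ contains no smooth normal field along an unstable disk. We prove that this property is $C^\infty$ open and dense, in any dimension. A rough diffeomorphism has finitely many ergodic Gibbs $u$-states. All of them are physical, their basins cover almost every point of every unstable leaf, and they mix exponentially up to a period. Nothing is assumed about the center Lyapunov exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$. The \emph{basin} $\cB(\mu)$ of an invariant probability $\mu$ consists of the points $x$ such that
$$
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(x)}\to\mu \quad\text{in the weak$^*$ topology,}
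$$
and $\mu$ is \emph{physical} if its basin has positive volume. Palis~\cite{Pal00} conjectured that a dense set of systems have finitely many physical measures, whose basins cover almost all of $M$.

We study this problem for $C^\infty$ \emph{partially hyperbolic diffeomorphisms with one-dimensional center}. This means that there is an invariant splitting $TM=E^u\oplus E^c\oplus E^s$, with $\dim E^c=1$, such that at every point
$$
\|Df|_{E^s}\|<\min\{1,\|Df|_{E^c}\|\}\quad\text{and}\quad \max\{1,\|Df|_{E^c}\|\}<\|(Df|_{E^u})^{-1}\|^{-1}.
$$
The dimensions of $E^u$ and $E^s$ are arbitrary.

The candidates for physical measures are the \emph{Gibbs $u$-states} of Pesin, Sinai~\cite{PS82}: the invariant probabilities with absolutely continuous conditional measures on unstable leaves. Bonatti, Viana~\cite{BoV00} and Alves, Bonatti, Viana~\cite{ABV00} obtained finiteness when the center is mostly contracting or mostly expanding, and Dolgopyat~\cite{Dol00} proved exponential mixing in a mostly contracting setting. Gan, Li, Viana, Yang~\cite{GLVY} found an open condition, partial volume expansion, under which the Gibbs $u$-states with a non-negative center exponent can be ignored. Other criteria appear in \cite{ViY13,HYY20} and, recently, in \cite{CM26,COSY26}. The main obstacle to a general theorem has been the Gibbs $u$-states with zero center exponent.

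Tsujii~\cite{Tsu05} overcame this obstacle for generic partially hyperbolic surface endomorphisms. For diffeomorphisms the stable holonomy is only H\"older continuous, and much less is known. Bortolotti~\cite{Bor} treated three-dimensional attractors with Lipschitz stable foliation. Tsujii, Zhang~\cite{TZ26} proved exponential convergence to a unique physical measure near the time-one map of a generic volume preserving three-dimensional Anosov flow. For positive center exponent there are rigidity theorems for Gibbs $u$-states, without rates \cite{Kat23,EPZ,BEFR}.

Our hypothesis concerns the regularity of $E^u\oplus E^s$. A \emph{normal field} is a section of $TM/E^u$ over a disk in an unstable leaf. We say that $f$ is \emph{rough} if there is $K\ge1$ such that every $C^K$ normal field with values in $(E^u\oplus E^s)/E^u$ vanishes identically.

\begin{main}\label{main.rough}
Let $f$ be a rough $C^\infty$ partially hyperbolic diffeomorphism with one-dimensional center. There is $q\ge1$ such that $f^q$ has finitely many ergodic Gibbs $u$-states $\mu_1,\dots,\mu_p$, and:
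\begin{itemize}
\item[(1)] Their supports are disjoint. Each basin $\cB(\mu_i)$, taken with respect to $f^q$, has positive volume, and the basins cover almost every point of every unstable leaf.
\item[(2)] Let $m$ be the volume of $M$, or one of the $\mu_i$, or the volume of an unstable leaf. For each $\gamma\in(0,1)$ there are $C,c>0$ such that
$$
\Big|\int(\varphi\circ f^{qn})\,\psi\,dm-\sum_{i=1}^p\int_{\cB(\mu_i)}\psi\,dm\int\varphi\,d\mu_i\Big|\le Ce^{-cn}\|\varphi\|_{C^\gamma}\|\psi\|_{C^\gamma}
$$
for all $n\ge0$. In the last case $\psi$ is a function on the leaf supported in a unit ball.
\end{itemize}
\end{main}

In particular, $f$ has finitely many physical measures, their basins cover a full volume set, and they are exactly its ergodic Gibbs $u$-states. If the unstable foliation is minimal then there is only one, and it mixes exponentially.

\begin{main}\label{main.dense}
Rough diffeomorphisms are open and dense among the $C^\infty$ partially hyperbolic diffeomorphisms with one-dimensional center.
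\end{main}

So the conclusion of Palis' conjecture, with exponential mixing, holds on an open and dense subset of this class, and on a $C^r$ dense subset for every $r$. Dynamical coherence, bunching and volume preservation are not needed. Some hypothesis is: the product of an Anosov map by the identity of the circle has no physical measure (see also \cite{CYZ20}). Roughness is not a necessary condition, and Theorem~\ref{main.rough} does not apply when $E^u\oplus E^s$ is smooth, as for contact Anosov flows.

The proof uses a Markov chain on unstable plaques, and shows that the chain damps test functions that oscillate along the center. The cancellation mechanism is that of Dolgopyat~\cite{Dol98}: of two nearby plaques, at least one sees a cancellation. The idea of deriving non-integrability at all scales from the non-smoothness of $E^u\oplus E^s$ along leaves comes from the templates of \cite{Tsu18,TZ23,EPZ}. Pairs of orbits with a common future are also basic in \cite{Kat23,BEFR}.

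Two further arguments remove the restrictions on the exponent and on the dimension. The first is a count: orbits that see few cancellations cannot merge, so there are too few of them to matter (Lemma~\ref{l.count}). The second replaces normal forms by a polynomial approximation in the spirit of Yomdin~\cite{Yom87}. It shows that, at most times, a jet of fixed order controls the distance between two plaques (Lemma~\ref{l.regular}).

\section{Preliminaries}

\subsection{Plaques and normal fields}
We use the following facts from \cite{HPS77} and \cite[Chapter 11]{BDV05}. The invariant bundles are H\"older. The unstable leaves are $C^\infty$, and $E^{cu}=E^u\oplus E^c$ is $C^\infty$ along them, with uniform bounds. The unstable foliation is absolutely continuous, with H\"older conditional densities. We denote by $\alpha\in(0,1/2)$ a H\"older exponent valid for all the objects below.

Passing to a double cover, we assume that $f$ preserves an orientation of $E^c$. Roughness lifts to the cover, and the conclusions of Theorem~\ref{main.rough} descend (disjointness of the supports will be deduced from the other conclusions).

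Let $\cN=TM/E^u$ and $\cN^c=E^{cu}/E^u$. Let $\omega$ be the $1$-form with kernel $E^u\oplus E^s$ that takes the value $1$ on the positive unit vector of $\cN^c$. Then $(f^j)^*\omega=a_j\omega$, where $a=a_1>0$ is smooth along unstable leaves. Fix $\lambda<1<\Lambda$ such that $\|Df^{\pm1}\|\le\Lambda$ and
\begin{equation}\label{eq.dom}
\|Df^j|_{E^s}\|\le C\lambda^j\min\{1,a_j\},\qquad \|(Df^j|_{E^u})^{-1}\|\le C\lambda^j\min\{1,a_j^{-1}\}.
\end{equation}

Cover $M$ by finitely many small charts $B^u(3)\times B^{cs}(3)$, products of closed balls, in which $E^u$ is almost horizontal and $E^c\oplus E^s$ is almost vertical. A \emph{graph} is a map $Y:B^u(3)\to B^{cs}(3)$ whose graph, also denoted $Y$, lies in an unstable leaf. Its \emph{center} is $(0,Y(0))$, and it is a \emph{plaque} if $|Y(0)|\le1$. We arrange that the points $(x,Y(x))$ with $|x|,|Y(0)|<1/2$ cover $M$. Let $X$ be the compact space of plaques, with the $C^0$ distance; plaques in different charts are at distance $1$.

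Normal fields on $Y$ are identified with vertical vector fields. Thus the difference $Z$ of two graphs is a normal field. If the graphs pass within $d$ of each other then $\|Z\|_0\le Cd^\alpha$. By interpolation,
\begin{equation}\label{eq.interp}
\|Z\|_{C^k}\le C_{k,\epsilon}\|Z\|_0^{1-\epsilon}\quad\text{for all $k$ and all $\epsilon>0$.}
\end{equation}
The \emph{center field} $e_Y$ is the section of $\cN^c$ over $Y$ given by
$$
\omega(e_Y(z))=\prod_{j\ge1}\frac{a(f^{-j}z)}{a(f^{-j}z_0)},\qquad z_0=\text{center of }Y.
$$
It is smooth, and depends H\"older continuously on $Y$.

Suppose that $f^{-j}(Y_1)$ lies in the part of $Y$ over $B^u(2)$. Let $g:B^u(3)\to B^u(2)$ represent $f^{-j}|_{Y_1}$, and put $\cD Z=(Df^jZ)\circ g$. Then $\cD e_Y$ is a positive multiple of $e_{Y_1}$.

\begin{lemma}\label{l.linear}
After increasing $\lambda<1$ and $\Lambda$, independently of $k$, the following hold.
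\begin{itemize}
\item[(1)] $\|\cD Z\|_{C^k}\le C_k\Lambda^j(\sup_B|Z|+\lambda^{jk}\|Z\|_{C^k})$, where $B$ is a ball of radius $C\lambda^j$ containing the image of $g$.
\item[(2)] $\dist_{C^0}(\cD Z,\RR e_{Y_1})\le C\lambda^j\|Z\|_{C^1}$.
\item[(3)] If $Y+Z$ is a graph close to $Y$, its image contains a graph $Y_1+Z_1$ with
$\|Z_1-\cD Z\|_{C^k}\le C_{j,k}\|Z\|_{C^{k+1}}\|Z\|_{C^k}$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivatives of $g$ are $O(\lambda^j)$, and those of the matrix of $Df^j$, as a function on $Y_1$, are $O(\Lambda^j)$. So $\|\cD Z\|_{C^k}\le C_k\Lambda^j\sum_{i\le k}\lambda^{ij}\sup_B|D^iZ|$, and (1) follows by interpolation on $B$.

For (2), write $Z=ye_Y+z$ with $z$ orthogonal to $\cN^c$, and iterate one step at a time. The component $z$ evolves by the action of $Df$ on $\cN/\cN^c$, so after $i$ steps its $C^1$ norm is $O(\lambda^i)\|Z\|_{C^1}$. At each step $y$ is composed with $f^{-1}$, multiplied by a constant, and increased by a term linear in $z$. The products of these constants are comparable to the $a_i$. By \eqref{eq.dom}, the derivative of $y$ after $j$ steps is $O(j\lambda^j)\|Z\|_{C^1}$.

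Part (3) is Taylor's formula for the graph transform.
\end{proof}

\subsection{A Markov chain on plaques}\label{ss.chain}
Put $F=f^T$, where $T$ is a large integer to be fixed in Section~\ref{s.nearby}. Each unstable leaf carries a smooth measure $\nu$, defined up to a constant factor, such that $f$ maps these measures to one another. They are the conditional measures of every Gibbs $u$-state.

In the $i$-th chart put $\tilde\phi_i(x,Y(x))=(1-|x|^2)^+(1-|Y(0)|^2)^+$. Let $\phi_i=\tilde\phi_i/\sum_j\tilde\phi_j$. For a plaque $Y$ of this chart, let $m_Y$ be the normalization of $\phi_i\nu|_Y$, extended by continuity to the case $|Y(0)|=1$.

Define a Markov chain on $X$ as follows. Given $Y_t$, draw $x$ with law $m_{Y_t}$, draw a chart $i$ with probability $\phi_i(Fx)$, and let $Y_{t+1}$ be the plaque of that chart through $Fx$. We call $Y_{t+1}$ a \emph{child} of $Y_t$. Let $PG(Y)=\EE_Y[G(Y_1)]$.

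A plaque has boundedly many children, and they are at mutual distances at least $c_T>0$. The transition probabilities are $\alpha$-H\"older, so $P$ is bounded on $C^\alpha(X)$. Each of them is at most $C\lambda^T$, with $C$ independent of $T$.

The sets $F^{-t}(Y_t)$ are nested and shrink to a point, the \emph{shadow} of the trajectory. Let $m^t$ be the law of $F^{-t}(x)$, where $x$ is drawn with law $m_{Y_t}$. Passing from $Fx$ to a new point of $Y_{t+1}$ preserves $\nu$ and replaces a density by local averages of it. This has two consequences.
\begin{itemize}
\item[(a)] For $t\ge s$, the density of $m^t$ with respect to $\nu$ at a point is an average of the density of $m^s$ over the $C\lambda^{T(s+1)}$-neighborhood of that point.
\item[(b)] Averaging changes a density with Lipschitz constant $l$ by at most $Cl$, and the result has Lipschitz constant at most $Cl$. Applying $F$ multiplies this constant by $C\lambda^T$. So, for large $T$, the densities of $m^t$ converge uniformly to the density of the law $m^\infty$ of the shadow.
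\end{itemize}
By (a), these densities are uniformly bounded and are supported in $B^u(1+C\lambda^T)$. They are bounded below on $B^u(1-\lambda^{T/2}/4)$ by a positive constant that depends on $T$.

A \emph{state} is a pair $s=(Y,\xi)$ with $Y\in X$ and a \emph{frequency} $\xi>0$. It defines the form $\omega_s=\xi\,\omega/\omega(e_Y)$ along $Y$. We extend the chain to states by giving the child $Y_1$ the frequency $\xi_1$ such that $\cD e_Y/\xi=e_{Y_1}/\xi_1$. Then
\begin{equation}\label{eq.phase}
\omega_{s_1}(\cD Z)=\omega_s(Z)\circ g .
\end{equation}

\section{Nearby plaques}\label{s.nearby}

The map $f$ need not be conformal on unstable leaves. So the difference of two nearby plaques, once normalized, need not be bounded in $C^k$. Here we show that at most times it is, for all nearby plaques at once.

\begin{lemma}\label{l.finite}
There is $N$ such that, for every plaque $Y$ and every small $d>0$, there is a linear space $V$ of continuous normal fields, with $\dim V\le N$, such that $\dist_{C^0}(Z,V)\le d^{12/\alpha}$ for every graph $Y+Z$ with $\|Z\|_0\le d$.
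\end{lemma}

\begin{proof}
Pull back by $f^j$, where $j=\lceil c\log(1/d)\rceil$ and $c$ is small. The two leaves become graphs in a common chart, at distance at most $C(\Lambda^jd)^\alpha$. Let $Q$ and $Q'$ be their Taylor polynomials of degree $r$ at the preimage of the center of $Y$. By \eqref{eq.interp}, $|Q'-Q|\le d^{\alpha/4}$. On a ball of radius $C\lambda^j$ the polynomials approximate the leaves within $C_r\lambda^{jr}$.

Let $\Psi(Q')$ be the map on $B^u(3)$ whose graph is contained in the $f^j$-image of the graph of $Q'$. By the implicit function theorem, $\Psi$ is a smooth $C^0$-valued map on the ball of radius $\Lambda^{-Cj}$ around $Q$, and its derivative of order $i$ is at most $C_{i,r}\Lambda^{Cij}$. Moreover,
$$
Z=\Psi(Q')-\Psi(Q)+O(\Lambda^j\lambda^{jr}).
$$
Fix $c$ so that $\Lambda^{Cj}\le d^{-\alpha/8}$. The Taylor remainder of order $i$ of $\Psi$ at $Q$ is then $O(d^{\alpha i/8})$. Take $r$ and $i$ large, independently of $d$, and let $V$ be spanned by the Taylor coefficients of order less than $i$.
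\end{proof}

We write $J^NZ(x)$ for the $N$-jet of $Z$ at $x$.

\begin{lemma}\label{l.remez}
For each $k$ there are $C_k,\beta_k>0$ with the following property. Let $V$ be a space of dimension at most $N$ of vector valued polynomials of degree less than $k$ on the unit ball. Then
$$
\{x:\ |J^NQ(x)|<\epsilon\sup|Q|\ \text{ for some }Q\in V\}
$$
has volume at most $C_k\epsilon^{\beta_k}$.
\end{lemma}

\begin{proof}
Let $V_j(x)$ be the kernel of $Q\mapsto J^jQ(x)$ in $V$. Work on an open set where these kernels have constant dimension. If $V_j=V_{j+1}$ there, then differentiating a section of $V_j$ shows that $V_j(x)$ does not depend on $x$; hence it is zero. So the dimensions decrease strictly until they vanish, and $V_N(x)=0$ on this set.

Therefore the Gram determinant of the $N$-jets of an orthonormal basis of $V$ is a non-zero polynomial of bounded degree. By compactness of the Grassmannian, its supremum is bounded below. On the set in the statement it is at most $C_k\epsilon^2$. We conclude by the Remez inequality \cite{BG73}: a polynomial of degree $r$ with supremum $1$ on the unit ball is smaller than $\tau$ in absolute value only on a set of volume $O(\tau^{1/r})$.
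\end{proof}

We now fix the constants. Let $D$ be the dimension of the manifold of $N$-jets of submanifolds of dimension $\dim E^u$. Let $\Gamma=\Lambda^{C_NT}\ge(\Lambda/\lambda)^{2T}$ be a Lipschitz constant for the action of $F^{\pm1}$ near the jets of unstable leaves. Define $\vartheta>0$ by
\begin{equation}\label{eq.theta}
\Gamma^{14D\vartheta}=\lambda^{-T/4}.
\end{equation}
Choose $k>\max\{K,N\}+1$ such that $\lambda^{kT}\le\Gamma^{-12}$. Neither $\vartheta$ nor $k$ depends on $T$. Finally, take $T$ large.

Let $s=(Y,\xi)$ be a state. If $\xi$ is large, let $V$ be given by Lemma~\ref{l.finite} for $d=\xi^{-\alpha/4}$; its precision is $\xi^{-3}$. Otherwise let $V=0$. Cover $B^u(2)$, with bounded overlap, by balls $B$ of radius $\varrho=C\lambda^T$, so that the preimage of any child lies in one of them. Let $\pi_B$ be the $L^2(B)$ projection onto polynomials of degree less than $k$.

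Apply Lemma~\ref{l.remez} to each $\pi_BV$, with $B$ rescaled to the unit ball and $\epsilon=\varrho$. Let $\Bad(s)$ be the union of the resulting exceptional sets and the complement of $B^u(1-\lambda^{T/2})$.

Consider a trajectory $(s_t)_{0\le t\le n}$, and put $x_t=F^{t-n}(\text{center of }Y_n)$. A step $t\le n-3$ is \emph{bad} if $F^{-3}(Y_{t+3})$ meets $\Bad(s_t)$, and \emph{good} otherwise. The $C\lambda^{3T}$-neighborhood of an exceptional set lies in the exceptional set for $2\epsilon$. So, by Section~\ref{ss.chain}, the probability that step $t$ is bad, given $s_0,\dots,s_t$, tends to $0$ uniformly as $T\to\infty$. Split the steps into residue classes modulo $3$ and apply the exponential Chebyshev inequality. For large $T$ we get
\begin{equation}\label{eq.bad}
\operatorname{Prob}(\text{more than $\vartheta n$ steps are bad})\le Ce^{-n}.
\end{equation}
A time $t\le n-3$ is \emph{regular} if step $t$ is good and, for every $i\le t$, at most $i/4$ of the steps $t-i,\dots,t-1$ are bad. By the maximal inequality, the number of irregular times is at most five times the number of bad steps.

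\begin{lemma}\label{l.regular}
Let $t$ be regular, with $\xi_t$ large and $\xi_t\le\Gamma^{3t}$. Suppose that an unstable leaf has, at some point, an $N$-jet within $\Gamma^3/\xi_t$ of the $N$-jet of $Y_t$ at $x_t$. Then it contains a graph $Y_t+Z$ with $\|\xi_tZ\|_{C^k}\le C_T$.
\end{lemma}

\begin{proof}
Let $m\le t$ be the integer part of $\log\xi_t/(3\log\Gamma)$. For $0\le i\le m$, the two jets at time $t-i$ are within $\Gamma^{i+3}/\xi_t\le\xi_t^{-1/2}$, and $\xi_{t-i}$ lies between $\xi_t^{2/3}$ and $\xi_t^{4/3}$. So for $t-m\le j\le t$ the leaf gives a graph $Y_j+Z_j$ with $\|Z_j\|_0\le\xi_j^{-\alpha/4}$. It lies within $\xi_j^{-3}\le\xi_t^{-2}$ of the space $V$ of $s_j$.

Put $z_j=\|Z_j\|_{C^k}$ and $p_j=|J^NZ_j(x_j)|$. By \eqref{eq.interp}, the error in Lemma~\ref{l.linear}(3) is an arbitrarily small multiple of $z_j$. Thus $z_{j+1}\le\Gamma z_j$ at every step.

Suppose that step $j$ is good, and let $B$ contain $F^{-1}(Y_{j+1})$. In the rescaled ball, $Z_j$ is within $C_k(\varrho^kz_j+\xi_t^{-2})$ of an element of $\pi_BV$ in the $C^N$ norm. Since $x_j\notin\Bad(s_j)$,
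$$
\sup_B|Z_j|\le C_k\varrho^{-1}(p_j+\varrho^kz_j+\xi_t^{-2}).
$$
By Lemma~\ref{l.linear} and the choice of $k$ and $T$,
$$
z_{j+1}\le\Gamma(p_j+\xi_t^{-2})+\Gamma^{-10}z_j .
$$
Because $t$ is regular, the product of the factors $\Gamma$ and $\Gamma^{-10}$ over the last $i$ steps is at most $\Gamma^{-7i}$. Also $p_{t-i}\le C\Gamma^{i+3}/\xi_t$ and $z_{t-m}\le C_k$. Hence
$$
z_t\le C_T\sum_{i\ge1}\Gamma^{-6i}\xi_t^{-1}+C_k\Gamma^{-7m}\le C_T/\xi_t.\qedhere
$$
\end{proof}

\section{Cancellation}\label{s.cancel}

From now on $f$ is rough and $T$ is fixed. Constants may depend on $T$ unless we say otherwise.

\subsection{Center profiles}
Put $\kappa=\alpha^2/100$. Let $L$ be a large constant, let $\rho>0$ be small in terms of $L$, and set
$$
n=\lceil L\log(1/\rho)\rceil,\quad W=\rho^{-\kappa},\quad \xi_{\min}=\rho^{-1+3\kappa},\quad \xi_\lo=\rho^{-1+\kappa},\quad \xi_\hi=\rho^{-1-\kappa}.
$$
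We call a quantity \emph{negligible} if it is $O(\rho^{10\kappa})$.

Let $G:X\to[-1,1]$ satisfy $\Lip G\le1/\rho$. In each chart, extend $G$ to all continuous maps on $B^u(3)$, with the same bounds. Fix a smooth increasing function $\chi_0$ that is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. Put
$$
\chi(\xi)=\chi_0(\xi/\xi_{\min}),\qquad w(\xi)=\chi_0(\xi/\xi_\lo)-\chi_0(\xi/\xi_\hi).
$$
Let $\cH$ be the real Hilbert space of functions in $L^2(\RR)$ with Fourier transform supported in $\{1/2\le|\tau|\le2\}$. The translations $S_\theta u=u(\cdot+\theta)$ are isometries of $\cH$, and
\begin{equation}\label{eq.shift}
c|\theta|\,\|u\|\le\|S_\theta u-u\|\le2|\theta|\,\|u\|\qquad\text{for }|\theta|\le1 .
\end{equation}
Let $\Omega$ be the Fourier multiplier of a smooth even function $b$, supported in that set, with $\int_0^\infty b(\tau)\,d\tau/\tau=1$. Let $\psi_0$ be a smooth bump function equal to $1$ near $0$. The \emph{profile} of $G$ at $s=(Y,\xi)$ is
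$$
\Phi(s)=w(\xi)\,W^{-1/2}\,\Omega\big[y\mapsto\psi_0(y/W)\,G(Y+ye_Y/\xi)\big]\in\cH .
$$
It satisfies $\|\Phi(s)\|\le C$.

For $0\le t\le n$ and $\varphi:B^u(3)\to\cH$, define
$$
\sigma_t(s;\varphi)=\EE\Big[\prod_{j=t}^n\chi(\xi_j)\;\langle\varphi(x_t),\Phi(s_n)\rangle\ \Big|\ s_t=s\Big],
$$
where $x_t$ is identified with its horizontal coordinate. Let $\epsilon>0$ be a small constant, to be fixed in Lemma~\ref{l.pair}. We call $\varphi$ \emph{admissible} if $\|\varphi(x)\|\le1$ and $\|\varphi(x)-\varphi(x')\|\le\epsilon|x-x'|^\alpha$ for all $x,x'$. Put
$$
M_t(s)=\sup\{\sigma_t(s;\varphi):\varphi\text{ admissible}\}.
$$
If $\varphi$ is admissible then so is $\varphi\circ g$. Therefore
\begin{equation}\label{eq.sub}
M_t(s)\le\chi(\xi)\,\EE[M_{t+1}(s_{t+1})\mid s_t=s].
\end{equation}
The purpose of this section is to prove the following.

\begin{proposition}\label{p.decay}
If $L$ is large then $M_0(s)\le2n/W$ for every state $s$ and all small $\rho$.
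\end{proposition}

\subsection{Comparing two states}
Two states $s=(Y,\xi)$ and $s'=(Y+Z,\xi')$ are \emph{adjacent} if $\xi\|Z\|_0$ is bounded by a fixed constant and $\log(\xi'/\xi)$ is negligible. Their \emph{phase} is the function $\omega_s(Z)$ on $B^u(3)$.

\begin{lemma}\label{l.couple}
The chains starting at adjacent states can be coupled so that, outside an event of negligible probability, the following hold for $j\le n$, as long as the frequencies remain larger than $\rho^{-1/2}$. The states $s_j$ and $s_j'$ are adjacent. Up to negligible errors,
$$
\xi_j\|Z_j\|_0\le C\xi\|Z\|_0,\qquad \omega_{s_j}(Z_j)=\omega_s(Z)\circ g_j,\qquad \xi_j\|Z_j\bmod\cN^c\|_0\le C\lambda^{Tj},
$$
where $g_j$ represents $F^{-j}|_{Y_j}$.
\end{lemma}

\begin{proof}
Match each child of $Y_j$ with the nearby child of $Y_j'$. If the evolution were linear, the formulas would follow from \eqref{eq.phase} and \eqref{eq.dom}. By induction, $d_j=\|Z_j\|_0\le C/\xi_j\le C\rho^{1/2}$. At each step the probability of failure and the change in $\log(\xi_j'/\xi_j)$ are $O(d_j^\alpha)$. By Lemma~\ref{l.linear}(3) and \eqref{eq.interp}, the nonlinear error in $\xi_jZ_j$ is $O(\xi_jd_j^{3/2})=O(\rho^{1/4})$. The sum of $n$ such errors is negligible.
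\end{proof}

\begin{lemma}\label{l.transport}
There is $L_1$, independent of $L$, with the following property. Let $s$ and $s'$ be adjacent, with phase equal, up to a negligible error, to a function $\theta$ of bounded $C^\alpha$ norm. If $n-t\ge L_1\log(1/\rho)$ then, for $\varphi$ of bounded $C^\alpha$ norm,
$$
\sigma_t(s';\varphi)=\sigma_t(s;S_{-\theta}\varphi)+O(1/W).
$$
Here $(S_{-\theta}\varphi)(x)=S_{-\theta(x)}\varphi(x)$.
\end{lemma}

\begin{proof}
Couple the chains. Trajectories that reach a frequency below $\xi_{\min}/2$ contribute nothing. For the others, the cutoffs and the points $x_t$, $x_t'$ differ negligibly. Lemma~\ref{l.couple} shows that $\xi_nZ_n-\theta(x_t)e_{Y_n}$ is negligible, if $L_1$ is large.

Only $\xi_n\ge\xi_\lo/2$ matters, and there $1/(\rho\xi_n)\le2W$. So for $|y|\le CW$,
$$
G(Y_n'+ye_{Y_n'}/\xi_n')=G\big(Y_n+(y+\theta(x_t))e_{Y_n}/\xi_n\big)+O(W^2\rho^{10\kappa}).
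$$
Translating $\psi_0(y/W)$ by $\theta(x_t)$ changes it by $O(1/W)$. Hence $\Phi(s_n')=S_{\theta(x_t)}\Phi(s_n)+O(1/W)$.
\end{proof}

Let $\ell\ge1$ and $\delta>0$ be two further constants. For the chain starting at $s$ at time $t$, put
$$
\bar\chi=\prod_{j=t}^{t+\ell-1}\chi(\xi_j),\qquad \bar M=\bar\chi\,M_{t+\ell}(s_{t+\ell}).
$$
By \eqref{eq.sub}, $M_t(s)\le\EE[\bar M]$. We say that $s$ is \emph{coherent at time $t$} if
\begin{equation}\label{eq.coherent}
M_t(s)>\EE[(1-\delta1_B)\bar M]+1/W
\end{equation}
for every event $B$ that depends on the next $\ell$ steps and has probability at least $\delta$. The next lemma is the only place in the proof of Theorem~\ref{main.rough} where roughness is used.

\begin{lemma}\label{l.pair}
Given $C_1,c_1>0$, one can choose $\epsilon,\ell,\delta$ so that the following holds for small $\rho$. Let $s=(Y,\xi)$ and $s'=(Y+Z,\xi')$ be adjacent, with $\xi\ge\xi_{\min}$ and $\|\xi Z\|_{C^k}\le C_1$. Suppose that at some $x\in B^u(1-\lambda^{T/2})$ the phase is negligible and $|J^N(\xi Z)(x)|\ge c_1$. If $n-t-\ell\ge L_1\log(1/\rho)$, then $s$ and $s'$ are not both coherent at time $t$.
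\end{lemma}

\begin{proof}
The phase $\theta$ has bounded $C^\alpha$ norm. We claim that its oscillation on $B^u(1-\lambda^{T/2}/2)$ is at least some $c_0\in(0,1)$. Otherwise a sequence of fields $\xi Z$ converges in $C^{k-1}$ to a normal field on a limit plaque. The limit has a non-zero $N$-jet at a point of that ball, and $\omega$ annihilates it on the whole ball. This contradicts roughness.

By continuity, $\theta$ takes on this ball two values with $|\theta_1-\theta_2|=c_0$. Fix $\epsilon$ much smaller than $c_0^2$. Let $g_\ell$ represent $F^{-\ell}|_{Y_{t+\ell}}$. Take $\ell$ so large that $\theta\circ g_\ell$, and $\varphi\circ g_\ell$ for admissible $\varphi$, have H\"older constants at most $\epsilon^2$. For $i=1,2$, let $B_i$ be the event that $|\theta\circ g_\ell-\theta_i|\le\epsilon$ everywhere. By the lower bound for densities in Section~\ref{ss.chain}, if $\ell$ is large then $B_i$ has probability at least some $c_2>0$. Let $B_i'$ be the corresponding events for $s'$ under the coupling. We will take $\delta\le\min\{\epsilon,c_2/2\}$.

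Suppose that both states are coherent. Put $U_i=\EE[\bar M;B_i]$, and define $u_i\in\cH$ by
$$
\langle v,u_i\rangle=\EE[\bar\chi\,\sigma_{t+\ell}(s_{t+\ell};v);B_i]\qquad\text{for constant }v\in\cH .
$$
Then $\|u_i\|\le U_i$. Choose an admissible $\varphi$ such that $\sigma_t(s;\varphi)$ exceeds the right hand side of \eqref{eq.coherent} for $B_1$ and for $B_2$. Since $\bar\chi\,\sigma_{t+\ell}(s_{t+\ell};\varphi\circ g_\ell)\le\bar M$ always,
$$
U_i\ge\EE[\bar\chi\,\sigma_{t+\ell}(s_{t+\ell};\varphi\circ g_\ell);B_i]>(1-\delta)U_i+1/W .
$$
In particular $1/W<\delta U_i$. So, for small $\delta$, every error $O(1/W)$ is at most $\epsilon U_i$. Put $v=\varphi(0)$. The function $\varphi\circ g_\ell-v$ is $C\epsilon$ times an admissible function. Therefore
$$
\langle v,u_i\rangle\ge(1-C\epsilon)U_i .
$$
In the same way we find $v'$, with $\|v'\|\le1$, such that $\langle v',u_i'\rangle\ge(1-C\epsilon)U_i'$ for $i=1,2$.

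Now apply Lemma~\ref{l.transport} at time $t+\ell$, with the phase $\theta\circ g_\ell$. By \eqref{eq.shift}, multiplication by $S_{\pm\theta\circ g_\ell}$ takes admissible functions to $1+C\epsilon$ times admissible functions. On $B_i$, the function $S_{-\theta\circ g_\ell}v''-S_{-\theta_i}v''$ is $C\epsilon$ times an admissible one, for every unit vector $v''$. It follows that
$$
|U_i'-U_i|\le C\epsilon U_i,\qquad \|u_i'-S_{\theta_i}u_i\|\le C\epsilon U_i .
$$
So $v$ and $S_{-\theta_i}v'$ are both within $C\sqrt\epsilon$ of $u_i/U_i$, and have norm at least $1/2$. Hence $\|S_{\theta_1-\theta_2}v'-v'\|\le C\sqrt\epsilon$, with $C$ independent of $\epsilon$. This contradicts \eqref{eq.shift}.
\end{proof}

\subsection{Counting coherent trajectories}
A trajectory $(s_t)_{0\le t\le n}$ is \emph{alive} if $\xi_t\ge\xi_{\min}$ for all $t$ and $w(\xi_n)\ne0$. Put $n_*=n-\ell-\lceil L_1\log(1/\rho)\rceil$.

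\begin{lemma}\label{l.count}
If $L$ is large then, for any initial state, the following event has probability at most $e^{-n/2}$: the trajectory is alive, and $s_t$ is coherent at time $t$ for all but at most $\vartheta n$ times $t\in[n/2,n_*]$.
\end{lemma}

\begin{proof}
By \eqref{eq.bad}, we may discard the trajectories with more than $\vartheta n$ bad steps. A time $t\in[n/2,n]$ is \emph{ordinary} for a trajectory if $t\le n_*$, $t$ is regular, and $s_t$ is coherent at time $t$. For large $L$, at most $7\vartheta n$ times are not ordinary.

First sort the trajectories by their set of ordinary times and by their sequence of charts. This gives at most $C^n$ classes, with $C$ independent of $T$. Next sort them by the center of $Y_n$ and by $\log\xi_n$, both up to $\rho^{10/\alpha}$. This multiplies the number of classes by at most $\rho^{-C}$, with $C$ independent of $L$.

We now refine the classes for $t=n-1,n-2,\dots$, down to $n/2$, maintaining the following property.
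\begin{itemize}
\item[$(*_t)$] For two trajectories in the same class and all $j\in[t,n]$, the $N$-jets of their leaves at $x_j$ and $x_j'$ are within $1/\xi_j$.
\end{itemize}
The property $(*_n)$ holds. Assume $(*_{t+1})$, and take two trajectories in the same class. We make three observations about time $t$.
\begin{itemize}
\item The jets are within $\Gamma^2/\xi_t$. The ratio $\log(\xi_t'/\xi_t)$ is negligible, because each step changes it by $O(\rho^{\alpha^2/2})$.
\item The displacement $x_n'-x_n$ is vertical, so $x_t'-x_t$ lies in a center-stable cone. Hence the distance between the jets is comparable to $|J^NZ(x_t)|$, where $Z=Y_t'-Y_t$.
\item The number $\omega_{s_j}(x_j'-x_j)$ is negligible for $j=n$. By \eqref{eq.phase} it changes by $O(\xi_j|x_j'-x_j|^2)$ at each step. It differs from the phase at $x_j$ by $O(\xi_j|x_j'-x_j|^{1+\alpha})$. So the phase $\omega_{s_t}(Z)$ is negligible at $x_t$.
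\end{itemize}

Suppose that $t$ is ordinary. We have $\xi_t\le2\xi_\hi\Gamma^{n-t}\le\Gamma^{3t}$ for large $L$. So Lemma~\ref{l.regular} gives $\|\xi_tZ\|_{C^k}\le C_T$. Since step $t$ is good, $x_t\in B^u(1-\lambda^{T/2})$. If the jets were more than $1/\xi_t$ apart, Lemma~\ref{l.pair} would apply, with constants $C_1,c_1$ that depend only on $f$ and $T$. But both states are coherent. Thus $(*_t)$ holds with no refinement.

If $t$ is not ordinary, we obtain $(*_t)$ by splitting each class into at most $C\Gamma^{2D}$ parts, with $C$ independent of $T$.

By \eqref{eq.theta}, the final number of classes is at most $\rho^{-C}C^n\lambda^{-Tn/4}$. Within a class, each $Y_t$ with $t\ge n/2$ is confined to a set of diameter $O(\rho^{\alpha/2})$. Such a set contains at most one child of any given plaque. So each class has probability at most $(C\lambda^T)^{n/2-1}$. The total is $O(\rho^{-C}(C\lambda^{T/4})^n)$, where the constant in the bracket is independent of $T$. For large $T$, this is $O(\rho^{-C}e^{-n})$, and the lemma follows for large $L$.
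\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.decay}]
Follow the chain from time $0$. Suppose that the current time $t$ is in $[n/2,n_*]$ and the current state is not coherent. Then choose an event $B$ for which \eqref{eq.coherent} fails, and advance $\ell$ steps; call this an \emph{attempt}. Otherwise use \eqref{eq.sub} and advance one step. We get
$$
M_0(s)\le C\,\EE[\,\Xi;\ \text{alive}\,]+n/W,
$$
where $\Xi$ is the product of the factors $1-\delta1_B$ over all attempts.

Each factor has conditional expectation at most $1-\delta^2$. So $\EE[\Xi(1-\delta^2)^{-A}]\le1$, where $A$ is the number of attempts. By Lemma~\ref{l.count}, alive trajectories have $A\ge\vartheta n/\ell$ outside an event of probability $e^{-n/2}$. Therefore
$$
M_0(s)\le C(1-\delta^2)^{\vartheta n/\ell}+Ce^{-n/2}+n/W.
$$
The constants $\delta$ and $\ell$ do not depend on $L$, so we may take $L$ large.
\end{proof}

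\section{Proof of Theorem~\ref{main.rough}}

\subsection{Improving the scale}
We first show that, up to a small error, $P$ turns a function varying at scale $\rho$ into a sum of iterates of functions varying at a coarser scale.

\begin{proposition}\label{p.scale}
There is $c>0$ such that, for small $\rho$ and every $G:X\to[-1,1]$ with $\Lip G\le1/\rho$,
$$
P^nG=\sum_{j=1}^nP^{n-j}G_j+R,\qquad n=\lceil L\log(1/\rho)\rceil,
$$
where $\|G_j\|_\infty\le C$, $\Lip G_j\le\rho^{-1+c}$ and $\|R\|_\infty\le\rho^c$.
\end{proposition}

\begin{proof}
Call a function on $X$ \emph{coarse} if it is bounded by a constant and varies by at most $\rho^{c'}$ between plaques at distance at most $\rho^{1-c'}$, for some fixed $c'>0$. By inf-convolution, a coarse function is within $\rho^{c'}$ of a bounded function with Lipschitz constant $C\rho^{-1+c'}$. So it suffices to find a decomposition with coarse $G_j$.

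Apply the identity $\int b(\tau/\xi)\,d\xi/\xi=1$ to the function $y\mapsto G(Y+ye_Y)$. It gives
\begin{equation}\label{eq.calderon}
G(Y)=G_\lo(Y)+\int_0^\infty G^*(Y,\xi)\,\frac{d\xi}\xi+O(\rho^\kappa),\qquad G^*(s)=W^{1/2}\,\Phi(s)(0).
\end{equation}
Here $G_\lo(Y)=\int h(y)\,G(Y+ye_Y/\xi_\lo)\,dy$ for a fixed Schwartz function $h$. The error comes from the frequencies above $\xi_\hi$ and from the cutoff $\psi_0$.

\emph{The low frequencies.} Let $m=\lceil c''\log(1/\rho)\rceil$, with $c''$ small. We show that $P^mG_\lo$ is coarse. Take plaques $Y$ and $Y+Z$ at distance at most $d=\rho^{1-c'}$, and couple $m$ steps of their chains. This fails with probability at most $C^md^\alpha$. By Lemma~\ref{l.linear} and \eqref{eq.interp},
$$
Z_m=ye_{Y_m}+O(\lambda^{Tm}d^{1-c'}+C^md^{3/2}),\qquad |y|\le C^md.
$$
The values of $G_\lo$ at the two final plaques therefore differ by
$$
O\big(C^md\,\xi_\lo+\rho^{-1}(\lambda^{Tm}d^{1-c'}+C^md^{3/2})+W(C^md)^\alpha\big).
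$$
This is a positive power of $\rho$ if $c''$ is small and $c'$ is much smaller.

\emph{The high frequencies.} The ratio $\xi_n/\xi_0$ does not depend on $\xi_0$. So $P^n$ takes the integral in \eqref{eq.calderon} to $\int\EE_{(Y,\xi)}[G^*(s_n)]\,d\xi/\xi$. Insert the identity
$$
1=\prod_{i=0}^n\chi(\xi_i)+\sum_{t=0}^n(1-\chi(\xi_t))\prod_{i=t+1}^n\chi(\xi_i).
$$
Evaluation at $0$ is a bounded functional on $\cH$, and only an interval of length $O(n)$ of values of $\log\xi$ matters. By Proposition~\ref{p.decay}, the first term contributes $O(n^2W^{-1/2})$.

The term $t=n$ contributes nothing, because $\chi=1$ on the support of $w$. The term $t=n-j$, with $j\ge1$, contributes $P^{n-j}G_j$, where
$$
G_j(Y)=\int(1-\chi(\xi))\,\EE_{(Y,\xi)}\Big[\prod_{i=1}^j\chi(\xi_i)\;G^*(s_j)\Big]\frac{d\xi}\xi .
$$
Only frequencies $\xi$ comparable to $\xi_{\min}$ matter here, and $G^*$ is bounded. So $G_j$ is bounded. Take two plaques at distance $d\le\rho^{1-\kappa}$ and give them the same such frequency. By Lemma~\ref{l.couple}, up to a negligible error $\xi_j\|Z_j\|_0\le C\xi_{\min}d$. Also $1/(\rho\xi_j)\le CW$ wherever $G^*$ does not vanish. Hence the two values of $G_j$ differ by $O(W\xi_{\min}d+W\rho^{10\kappa})=O(\rho^\kappa)$. So $G_j$ is coarse.
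\end{proof}

\subsection{The asymptotics of $P$}

\begin{proposition}\label{p.spectrum}
For all small $\beta>0$ there are $c>0$, an integer $q_0\ge1$ and a finite rank operator $\Pi$ on $C^0(X)$ such that
$$
\|P^{q_0t}G-\Pi G\|_\infty\le Ce^{-ct}\|G\|_{C^\beta}.
$$
\end{proposition}

\begin{proof}
In Proposition~\ref{p.scale}, the remainder satisfies $\|R\|_{C^\alpha}\le\rho^{-C}$, because $P$ is bounded on $C^\alpha(X)$. By interpolation, $\|R\|_{C^\beta}\le1$ for small $\beta$. Adding $R$ to $G_n$, we get
\begin{equation}\label{eq.renew}
P^nG=\sum_{j=1}^nP^{n-j}G_j,\qquad \sum_j\|G_j\|_{C^\beta}\le Cn\rho^{-\beta(1-c)}.
\end{equation}

For $|z|<1$ put $\cR(z)G=\sum_{t\ge0}z^tP^tG\in C^0(X)$. Let $\|G\|_{C^\beta}\le1$. By inf-convolution, write $G=G'+\sum_{i\ge i_0}G^{(i)}$, where
$$
\|G^{(i)}\|_\infty\le C2^{-\beta i},\qquad \Lip G^{(i)}\le C2^{(1-\beta)i},
$$
and $G'$ has Lipschitz norm bounded in terms of $i_0$. Apply \eqref{eq.renew} to $G^{(i)}$, with $\rho=2^{-i}$ and $n=n_i=O(i)$. The resulting pieces have total $C^\beta$ norm $O(i2^{-\beta ci})$. Moreover,
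$$
\cR(z)G^{(i)}=\cR(z)\sum_{j\le n_i}z^jG^{(i)}_j+E_i(z),
$$
where $E_i$ is a polynomial of degree less than $n_i$ whose coefficients are $O(i2^{-\beta ci})$ in $C^0$.

Fix $\eta>0$ small and then $i_0$ large. Bounded sets of Lipschitz functions are precompact in $C^\beta$. So there is a fixed finite-dimensional space $\cF\subset C^\beta(X)$ that contains an element within $1/4$ of $G'$. Summing over $i$, we obtain
$$
\cR(z)G=\cR(z)H+\cR(z)\sum_{j\ge0}z^jG_{[j]}+E(z),\qquad \sum_je^{\eta j}\|G_{[j]}\|_{C^\beta}\le\frac12 .
$$
Here $H\in\cF$ is bounded, and $E$ is bounded and holomorphic on $|z|<e^\eta$. Apply the same identity to each $G_{[j]}$ and iterate. This gives
\begin{equation}\label{eq.resolvent}
\cR(z)G=\cR(z)H(z)+E(z),
\end{equation}
with $H(z)\in\cF$ and $E(z)\in C^0(X)$ holomorphic and uniformly bounded on $|z|<e^\eta$.

Let $\mathbf e$ be the column of elements of a basis of $\cF$. Use \eqref{eq.resolvent} for the entries of $P\mathbf e$. We find
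$$
\cR(z)\mathbf e=\mathbf e+z\cR(z)P\mathbf e=\mathbf e+zA(z)\cR(z)\mathbf e+zE(z),
$$
where $A(z)$ is a holomorphic matrix. As $\det(I-zA(z))=1$ at $z=0$, the function $\cR(z)\mathbf e$ is meromorphic on $|z|<e^\eta$. Its poles on the unit circle are simple, because $\|P^t\|_{C^0\to C^0}\le1$. By \eqref{eq.resolvent} and Cauchy's formula,
$$
P^tG=\sum_\zeta\zeta^t\,\Pi_\zeta G+O(e^{-ct}\|G\|_{C^\beta}).
$$
The sum is over a finite subset of the unit circle, and each $\Pi_\zeta$ is a non-zero operator of finite rank. By density, the expansion holds for continuous $G$ with an error $o(1)$.

It remains to see that each $\zeta$ is a root of unity. Take $G\ne0$ with $PG=\zeta G$. The set where $|G|$ is maximal is invariant under the chain, and on it $G(Y_1)=\zeta G(Y_0)$ almost surely. So $P^t(G^r)=\zeta^{rt}G^r$ on that set, for every $r\ge1$. Hence all the powers $\zeta^r$ belong to the finite set. Let $q_0$ be a common order, and $\Pi=\sum_\zeta\Pi_\zeta$.
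\end{proof}

\subsection{Conclusion}
Put $Q=P^{q_0}$ and $q=Tq_0$. Since $\Pi$ has finite rank, $Q$ has finitely many ergodic stationary measures $\pi_i$, and $\Pi G=\sum_ih_i\,\pi_i(G)$. The functions $h_i\ge0$ are continuous and $Q$-invariant, and their sum is $1$. Moreover $h_i=1$ on $\supp\pi_i$.

\emph{The empirical measure of $(Y_{q_0t})_t$ converges almost surely to one of the $\pi_i$.} Indeed, for H\"older $G$ we have $G-\Pi G=u-Qu$, with $u=\sum_tQ^t(G-\Pi G)$ bounded. So the averages of $G-\Pi G$ tend to $0$ almost surely. The bounded martingales $h_i(Y_{q_0t})$ converge. Thus the empirical measure converges to a convex combination of the $\pi_i$. Each $h_i$ is constant almost everywhere for the limit, so the limit is a single $\pi_i$. The probability that it is $\pi_i$ equals $h_i(Y_0)$.

Define $\mu_i=\int m_Y\,d\pi_i(Y)$. Start the chain with law $\pi_i$. Then $f^{qt}_*m^{q_0t}=\mu_i$ for all $t$. By (b) of Section~\ref{ss.chain}, $f^{qt}_*m^\infty\to\mu_i$ in total variation. So $\mu_i$ is $f^q$-invariant, and it is a Gibbs $u$-state.

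Now let $x$ be the shadow of any trajectory whose empirical measure tends to $\pi_i$, and let $\varphi$ be continuous. Put $G_r(Y)=\int\varphi\circ f^{-qr}\,dm_Y$. As $r\to\infty$, the difference $\varphi(f^{qt}x)-G_r(Y_{q_0(t+r)})$ tends to $0$ uniformly in $t$. Also $\pi_i(G_r)=\mu_i(\varphi)$. Hence $x\in\cB(\mu_i)$.

It follows that $\mu_i(\cB(\mu_i))=1$, so $\mu_i$ is ergodic. The law of the shadow has positive density on $B^u(1/2)$. So the basins cover almost every point of every unstable leaf, and there is no other ergodic Gibbs $u$-state. On the open set of plaques where $h_i>0$, the basin $\cB(\mu_i)$ has positive leaf volume. By absolute continuity it has positive volume. We discard repetitions among the $\mu_i$, if any.

To prove (2), first let $m$ be a leaf volume, and write $m'=\psi m$. Let $G(Y)=\int\varphi\,dm_Y$, and take $\beta\le\alpha\gamma$ small. Start the chain at time $q_0t$, from the signed measure $\hat m_t$ on $X$ obtained from $f^{qt}_*m'$ by drawing a chart as in Section~\ref{ss.chain}. The averaging then only acts on the density of $m'$ at scales below $C\lambda^{qt}$, as in (a). So for all $r\ge0$,
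$$
\int\varphi\circ f^{q(t+r)}\,dm'=\hat m_t(Q^rG)+O(e^{-ct})=\hat m_t(\Pi G)+O(e^{-ct}+e^{-cr}),
$$
with constants proportional to $\|\varphi\|_{C^\gamma}\|\psi\|_{C^\gamma}$. Thus $\int\varphi\circ f^{qn}\,dm'$ converges exponentially fast. Its limit equals its Ces\`aro limit, which is $\sum_im'(\cB(\mu_i))\,\mu_i(\varphi)$. The volume of $M$ and the measures $\mu_i$ are superpositions of leaf measures with uniformly H\"older densities. So (2) follows for them by integration.

Finally, by (2), the limit $\lim_nf^{qn}_*m_Y$ depends continuously on $Y\in X$. It equals $\mu_i$ when $m_Y(\cB(\mu_i))=1$. Every point of $\supp\mu_i$ lies in the central part of a plaque that is a limit of such plaques. Hence the supports are disjoint. This proves Theorem~\ref{main.rough}.

\section{Proof of Theorem~\ref{main.dense}}

\subsection{Tempered fields}
Fix $f_0$, and constants $\lambda,\Lambda$ that are valid on a neighborhood of it. In this section $\Gamma=\Lambda^{2T}$, the integer $k$ is large in terms of $\lambda$ and $\Lambda$, and $T$ is large in terms of $k$. Let $\cU$ be a small $C^\infty$ neighborhood of $f_0$. We write $W^u(x,1)$ for the closed unit ball in an unstable leaf.

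Let $h\in\cU$, and let $Z$ be a $C^k$ normal field near $x$. Let $Z_j$ be the restriction of $Dh^{jT}Z$ to $W^u(h^{jT}x,1)$. Put $z_j=\|Z_j\|_{C^k}$ and $b_j=\sup|Z_j|$. As in Lemma~\ref{l.linear}(1),
\begin{equation}\label{eq.LY}
z_{j+1}\le\Gamma(b_j+\lambda^{kT}z_j),\qquad b_j\ge\Gamma^{-j}|Z(x)|.
\end{equation}

Define $\cK(h)$ to be the set of triples $(\Delta,p,Z)$ with the following properties.
\begin{itemize}
\item $\Delta$ is a compact $h$-invariant set, and $p\in\Delta$.
\item $Z$ is a normal field on $W^u(p,1)$, with values in $(E^u\oplus E^s)/E^u$, and $\sup|Z|=1$.
\item For every $j\ge0$, $Z$ is a restriction of the image under $Dh^{jT}$ of a normal field on $W^u(h^{-jT}p,1)$ whose $C^{k-1,1}$ norm is at most $2\Gamma^{2j+3}$.
\end{itemize}
Give $\Delta$ and the graph of $Z$ the Hausdorff topology. By the Arzel\`a--Ascoli theorem, $\cK(h)$ is compact and depends upper semicontinuously on $h$.

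\begin{lemma}\label{l.tempered}
If $h\in\cU$ has a non-zero $C^k$ normal field with values in $(E^u\oplus E^s)/E^u$, then $\cK(h)$ contains a triple for which $\Delta$ contains no unstable disk.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of the transversals $\{0\}\times B^{cs}(1)$ of the charts. It meets every sufficiently large unstable ball. There is $r>0$ such that every unit unstable ball contains an unstable $r$-ball at distance at least $r$ from $\Sigma$. Choosing nested balls, we find $x$ with $Z(x)\ne0$ whose orbit under some iterate of $h$ eventually stays away from $\Sigma$. The $\omega$-limit set of $x$ for that iterate contains no unstable disk. By Baire's theorem, neither does its $\omega$-limit set $\Delta$ for $h$.

By \eqref{eq.LY}, the sequence $\Gamma^{2j}z_j$ is unbounded. Let $j+1$ be a time at which it sets a record. Then $z_j\le\Gamma^2z_{j+1}$, so $z_{j+1}\le\Gamma b_j+\Gamma^3\lambda^{kT}z_{j+1}$ and $z_{j+1}\le2\Gamma b_j$. Hence $z_{j-i}\le2\Gamma^{2i+3}b_j$ for all earlier times $j-i$. Take a limit of $(\Delta,h^{jT}x,Z_j/b_j)$ along these times.
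\end{proof}

Suppose that $f_0$ is rough with constant $K$, and take $k>K+1$. Then $\cK(f_0)=\emptyset$. By upper semicontinuity, $\cK(h)=\emptyset$ for $h$ near $f_0$. By Lemma~\ref{l.tempered}, such $h$ are rough. This proves openness.

\subsection{Density}
By Fort's theorem \cite{For51}, an upper semicontinuous map from a Baire space to the compact subsets of a compact metric space is continuous on a residual set. Let $f\in\cU$ be a continuity point of $\cK$. We will show that $f$ is rough.

Suppose that it is not, and take $(\Delta,p,Z)\in\cK(f)$ as in Lemma~\ref{l.tempered}. There is a small disk $A$ in the interior of $W^u(p,1)$, disjoint from $\Delta$, on which $Z$ does not vanish. The backward iterates of $A$ converge to $\Delta$. After shrinking $A$, it is at positive distance from their union.

\emph{The perturbations.} Take distinct interior points $z_1,\dots,z_J$ of $A$, with $J$ large. They are not periodic, and lie on different orbits. Near $z_i$ use coordinates $(x,y,v)\in E^u\oplus E^c\oplus E^s$. Let $l_i$ be a linear form on $E^s$ with $l_i(Z(z_i))=1$.

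Let $\varrho>0$ be small and $U=\bigcup_iB(z_i,\varrho)$. For $t\in\RR^J$ near $0$, take a smooth family $\phi_t$ of diffeomorphisms, supported in $U$, with $\phi_0=\mathrm{id}$ and
$$
\phi_t(x,y,v)=(x,\,y+t_il_i(v),\,v)\quad\text{on }B(z_i,\varrho/2).
$$
Put $f_t=f\circ\phi_t$. By continuity, there are $(\Delta_t,p_t,Z_t)\in\cK(f_t)$ that converge to $(\Delta,p,Z)$ as $t\to0$. Let $A_t\subset W^u_{f_t}(p_t,1)$ be a disk close to $A$. For small $\varrho$, and then small $t$, its backward iterates stay away from $U$. So they are the same for $f_t$ and for $f$.

\emph{Two parameters with almost the same data.} Consider, at each point of $A_t$, the triple formed by the point, the tangent space and the vector $Z_t$. Pull back by $f^{jT}$. On a ball of radius $C\lambda^{jT}$, the leaf and the field are determined by their Taylor polynomials of degree less than $k-1$, up to $C\Gamma^{2j}\lambda^{(k-1)jT}$. The coefficients of these polynomials are $O(\Gamma^{2j})$. Pushing forward multiplies errors by at most $\Gamma^{Cj}$, with $C$ independent of $k$.

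Given a small $\epsilon>0$, choose $j$ with $\lambda^{jT}$ comparable to $\epsilon^2$. As $k$ is large, the data on $A_t$ are determined up to $O(\epsilon^2)$ by the base point and the Taylor coefficients, known to a fixed power of $\epsilon$. This leaves $O(\epsilon^{-C_2})$ possibilities, where $C_2$ does not depend on $J$.

Take $J>2C_2$. The set $(\epsilon\mathbb Z\cap[0,\sqrt\epsilon])^J$ has at least $\epsilon^{-J/2}$ elements. So it contains $t\ne t'$ whose data agree up to $O(\epsilon^2)$. Choose $i$ such that $\tau=|t_i-t_i'|$ is maximal; then $\epsilon\le\tau\le\sqrt\epsilon$.

\emph{A test point.} There is $x\in A_t\cap B(z_i,\varrho/4)$ such that the forward $f$-orbit of $y=f_t(x)$ avoids $U^+=\bigcup_rB(z_r,2\varrho)$. To see this, fix $j_0$ such that $f^{j_0}$ expands unstable cones by a large factor. For small $\varrho$, the set $\bigcup_rB(z_r,50\varrho)$ is disjoint from its first $j_0$ iterates. A disk of radius $20\varrho$, tangent to the unstable cone, that meets $U^+$ contains a disk of radius $5\varrho$ that does not. The latter avoids $U^+$ for $j_0$ more iterates, and by then it contains a disk of radius $20\varrho$. The same happens initially to $f_t(A_t\cap B(z_i,\varrho/4))$. A nested sequence of disks gives $x$.

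Let $x'\in A_{t'}$ have data within $O(\epsilon^2)$ of those of $x$, and put $y'=f_{t'}(x')$. In what follows $C$ and $c$ are independent of $\varrho$, and $\epsilon\to0$ with $\varrho$ fixed. Put $\varsigma=\tau\varrho+o(\tau)$.

The disk $A$ is tangent to $\{y=0,v=0\}$ at $z_i$. So $y$ and $y'$, and the unstable spaces at these points, are $O(\varsigma)$ apart. On the other hand,
\begin{equation}\label{eq.gap}
Df_{t'}Z_{t'}(x')-Df_tZ_t(x)=(t_i'-t_i)\,Df(\partial_y)+O(\varsigma),
\end{equation}
where we represent normal vectors by vectors orthogonal to $E^u$ before applying the derivative.

Slide $y'$ along its unstable leaf, by a distance $O(\varsigma)$, to a point $y''$ with the following property. The displacement $d_j$ from $f^j(y)$ to $f^j(y'')$ stays in a center-stable cone, and is smaller than $\varrho$, up to a time $j_*$ at which $|d_{j_*}|\ge c\varrho$; we allow $j_*=\infty$. Such a point is obtained by intersecting the successive images of the leaf with center-stable disks through $f^j(y)$. Until time $j_*$ both orbits avoid $U$. Sliding changes the unstable space and the vector $Df_{t'}Z_{t'}$ by $O(\varsigma)$, because both have bounded derivatives along the leaf.

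We claim that $E^s_{f_t}(y)$ and $E^s_{f_{t'}}(y'')$ are also $O(\varsigma)$ apart. Let $\eta>0$ be small, with $\lambda e^{2\eta}<1$. For small $\varrho$, we have $|d_j|\le Ce^{\eta j}a_j(y)|d_0|$ for $j\le j_*$. Pulling back $j$ steps contracts angles near $E^s$ by the factor $Ce^{\eta j}\lambda^j/a_j(y)$. So the angle in question is at most
$$
C\sum_{j<j_*}\frac{e^{\eta j}\lambda^j}{a_j(y)}\,|d_j|+C\,\frac{e^{\eta j_*}\lambda^{j_*}}{a_{j_*}(y)}\le C|d_0|+C(\lambda e^{2\eta})^{j_*}\frac{|d_0|}{\varrho}.
$$
Since $j_*\to\infty$ as $\epsilon\to0$, the claim follows.

The two vectors on the left of \eqref{eq.gap} are thus within $O(\varsigma)$ of $E^u_{f_t}(y)\oplus E^s_{f_t}(y)$. But $Df(\partial_y)$ is at distance at least $c$ from this hyperplane. Hence $c\tau\le C\tau\varrho+o(\tau)$, which is false for small $\varrho$.

So every continuity point of $\cK$ is rough. These points are dense in $\cU$, and Theorem~\ref{main.dense} is proved.

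\end{document}
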